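\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fock}{\mathcal{F}^q}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{v}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{$q$-Gaussian algebras freely absorb the free group factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $|q|<1$ and $2\le n<\infty$. In the Fock representation of the relations
\[ a_i^*a_j=\delta_{ij}1+qa_ja_i^*,\qquad i,j=1,\ldots,n, \]
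the operators $a_i+a_i^*$ generate the $q$-Gaussian $C^*$-algebra $A_q$ and the $q$-Gaussian factor $M_q$. These algebras were known to be free products when $|q|$ is small in terms of $n$. We prove that for every $|q|<1$
\[ A_q\simeq A_q*\Sc_\infty,\qquad M_q\simeq M_q*L(\F_\infty), \]
where $\Sc_\infty$ is the $C^*$-algebra of an infinite free semicircular family. The second isomorphism is a case of a general splitting theorem. It holds for the von Neumann algebra of any tuple of at least two variables with analytic conjugate variables, with no smallness or convexity assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem about an operator algebra given by deformed commutation relations is to decide which features of the relations survive in its isomorphism class. The best studied example is the $q$-CCR of Bo\.zejko and Speicher \cite{BS},
\[ a_i^*a_j=\delta_{ij}1+qa_ja_i^*,\qquad i,j=1,\ldots,n,\quad -1<q<1 . \]
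Following results for small $|q|$ in \cite{JSW,DN}, Kuzmin \cite{Kuzmin} identified the $C^*$-algebra of their Fock representation for all $|q|<1$. It is the Cuntz-Toeplitz algebra, so it forgets $q$ and remembers $n$.

This article is about the real part of that algebra. The operators $X_i=a_i+a_i^*$ on the Fock space generate the $q$-Gaussian $C^*$-algebra $A_q$, whose weak closure is the $q$-Gaussian von Neumann algebra $M_q$ \cite{BKS}. For $n\ge2$ the algebra $A_q$ is not nuclear, so the classification theorems used in \cite{Kuzmin} do not apply to it. At $q=0$ the $X_i$ are free semicircular elements. We write $\Sc_n$ for $A_0$; its weak closure is the free group factor $L(\F_n)$. Most of what is known about these two algebras comes from their decomposition as free products. For $q\neq0$ the generators are not free, and it is natural to ask whether such a decomposition exists at all.

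Our main result answers this on the whole interval. All free products below are reduced.

\begin{theorem}\label{mainC}
Let $|q|<1$ and $2\le n<\infty$. There is a trace preserving isomorphism
\[ A_q\simeq A_q*\Sc_\infty , \]
and hence $M_q\simeq M_q*L(\F_\infty)$. The isomorphism can be chosen to fix $X_2,\ldots,X_n$ and to move $X_1$ arbitrarily little in norm.
\end{theorem}

For von Neumann algebras the commutation relations are not needed. Recall that a conjugate variable of $X_1$ is an element $\xi$ with $\tau(\xi P)=(\tau\otimes\tau)(\partial P)$ for all polynomials $P$ in $X_1,\ldots,X_n$, where $\partial$ is the free difference quotient in the first variable \cite{V5}. We call it analytic if it is a convergent power series in the generators, see Definition~\ref{analytic}.

\begin{theorem}\label{mainW}
For a finitely generated tracial von Neumann algebra $M$ the following are equivalent.
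\begin{enumerate}[\rm(i)]
\item $M\simeq M*L(\F_\infty)$.
\item $M$ has self-adjoint generators $X_1,\ldots,X_n$, $n\ge2$, such that $X_1$ has an analytic conjugate variable and the distribution of $X_2$ has no atoms.
\end{enumerate}
\end{theorem}

One can read this as an analogue of Stallings' theorem on ends of groups: a sufficiently regular derivation into the coarse bimodule forces the algebra to split. The condition on $X_2$ is automatic if $X_2$ also has a bounded conjugate variable (Lemma~\ref{density}). So the theorem applies to every bounded solution, in at least two variables, of the Schwinger-Dyson equation of an arbitrary polynomial potential.

\begin{corollary}\label{cor}
Let $M$ be as in Theorem~\ref{mainW}{\rm(ii)}, for instance $M=M_q$.
\begin{enumerate}[\rm(a)]
\item $M*Q\simeq M$ for every hyperfinite tracial $Q$ with separable predual.
\item If $M*Q\simeq L(\F_\infty)$ for some $Q$, then $M\simeq L(\F_\infty)$.
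\item The group $\mathrm{Aut}(L(\F_\infty))$ embeds into $\mathrm{Out}(M)$.
\end{enumerate}
\end{corollary}

Guionnet and Shlyakhtenko \cite{GS} proved that $A_q\simeq\Sc_n$ when $|q|$ is small in terms of $n$. Outside such a perturbative range we know of no earlier free decomposition of $A_q$ or $M_q$. Several properties of free products had been established one at a time for all $|q|<1$. The algebra $M_q$ is a strongly solid factor \cite{Ricard,Avsec}, and $A_q$ is simple \cite{AJW} and selfless \cite{KP}. Miyagawa and Speicher \cite{MS} computed the conjugate variables of the $q$-Gaussians, and we use their formula. For general tuples with Lipschitz conjugate variables, Dabrowski and Ioana \cite{DI} proved primeness and the absence of Cartan subalgebras.

The closest earlier results concern $q=0$. OpenAI \cite{OAI} proved that the free group factors are isomorphic. Shlyakhtenko \cite{Shl26} proved that $\Sc_n\simeq\Sc_\infty$ for $n\ge2$, together with absorption results for reduced free group $C^*$-algebras. The plan of our proof belongs to these papers: a trace preserving flow moves the generators very little and a long word by a definite amount, and an isomorphism arises as a limit of such moves. We claim no novelty for this plan or for the group theoretic Proposition~\ref{word}, although we prove everything that we need. The new point is that no free splitting has to be given in advance. We build the flow from a conjugate variable. The failure of freeness then appears as a single force term, which can be made arbitrarily small. For $A_q$ the required norm estimate is proved in the Cuntz-Toeplitz algebra of the $q$-CCR.

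We do not decide for which $q$ the factor $M_q$ is a free group factor. The proof also needs $n<\infty$. For $n=\infty$ the factors $M_q$ are pairwise non-isomorphic \cite{DY}.

\section{Setup}

Apart from algebras of operators on the Fock space, all operator algebras are unital and carry a faithful tracial state $\tau$, and isomorphisms preserve it. We write $\|x\|_2=\tau(x^*x)^{1/2}$, and $\odot$ is the algebraic tensor product.

\begin{definition}[Fock representation]
Let $e_1,\ldots,e_n$ be the standard basis of $\mathbb{C}^n$. The space $\Fock$ is the completion of $\bigoplus_{k\ge0}(\mathbb{C}^n)^{\otimes k}$ in which different summands are orthogonal and
\[ \langle f_1\otimes\cdots\otimes f_k,\ g_1\otimes\cdots\otimes g_k\rangle=\sum_{\pi\in S_k}q^{\mathrm{inv}(\pi)}\prod_{i=1}^k\langle f_{\pi(i)},g_i\rangle . \]
The vacuum vector is denoted by $\Omega$. The bounded operators $L_if=e_i\otimes f$ satisfy $L_i^*L_j=\delta_{ij}1+qL_jL_i^*$.
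\end{definition}

\begin{definition}[$q$-Gaussian algebras]
Put $X_i=L_i+L_i^*$, $A_q=C^*(1,X_1,\ldots,X_n)$ and $M_q=A_q''$. For a finite tensor $f$, the Wick word $W(f)$ is the polynomial in the $X_i$ with $W(f)\Omega=f$.
\end{definition}

We use the following facts from \cite{BKS}. The vacuum state is a faithful trace on $M_q$, and each $X_i$ has an atomless distribution. The operator $W(e_{i_1}\otimes\cdots\otimes e_{i_k})$ is a linear combination of products $L_{j_1}\cdots L_{j_p}L_{j_{p+1}}^*\cdots L_{j_k}^*$, where $(j_1,\ldots,j_k)$ is a permutation of $(i_1,\ldots,i_k)$.

\begin{definition}[Semicircular algebras]
For $1\le m\le\infty$, $\Sc_m$ is the $C^*$-algebra generated by $m$ free standard semicircular elements $S_1,S_2,\ldots$. The generator of $\Sc_1$ is also written $S$, and its distribution on $[-2,2]$ is $\sigma$. We put $(a\otimes b)\#x=axb$.
\end{definition}

In $A*\Sc_1$ one can realize $S=\ell+\ell^*$, where $\ell^*a\ell=\tau(a)$ for $a\in A$, see \cite{Shl98}. Hence, for $a_i,b_i\in A$,
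\begin{equation}\label{khin}
\Big\|\sum_i a_iSb_i\Big\|\le\Big\|\sum_{i,j}\tau(a_i^*a_j)b_i^*b_j\Big\|^{1/2}+\Big\|\sum_{i,j}\tau(b_ib_j^*)a_ia_j^*\Big\|^{1/2}.
\end{equation}

\begin{definition}[Analytic elements]\label{analytic}
Let $Y=(Y_i)$ be a finite tuple in a $C^*$-algebra and $R=(R_i)$ a tuple of positive numbers. For a formal power series $F$ in noncommuting variables $t_i,t_i^*$, let $\|F\|_R$ be the sum obtained by replacing each coefficient by its modulus and both $t_i$ and $t_i^*$ by $R_i$. An element is \emph{analytic in $Y$} if it equals $F(Y)$, where $\|F\|_R<\infty$ for some $R$ with $R_i>\|Y_i\|$ for all $i$.
\end{definition}

Analytic elements form a $*$-algebra, and they stay analytic when $Y$ is enlarged.

\begin{definition}[Conjugate variable]
Let $\partial$ be the derivation on polynomials in $X_1,\ldots,X_n$ with $\partial X_1=1\otimes1$ and $\partial X_i=0$ for $i\ge2$. The bimodule structure is $x(a\otimes b)y=xa\otimes by$. A conjugate variable of $X_1$ is an element $\xi$ such that $\tau(\xi P)=(\tau\otimes\tau)(\partial P)$ for all $P$. It is unique and self-adjoint.
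\end{definition}

\begin{proposition}[Conjugate variable of the $q$-Gaussians, \cite{MS}]\label{MS}
In $A_q$ the element $X_1$ has a conjugate variable which is analytic in $(X_1,\ldots,X_n)$.
\end{proposition}
\begin{proof}
Let $r_j$ delete the last factor of a basis tensor if that factor is $e_j$, and let it annihilate all other basis tensors and $\Omega$. It is shown in \cite{MS} that the $r_j$ are bounded and that the conjugate variable is given by
\[ \xi\Omega=\sum_{m\ge0}(-1)^mq^{m(m+1)/2}\xi_m . \]
Here $\xi_m\in(\mathbb{C}^n)^{\otimes(2m+1)}$ is a sum of $n^m$ vectors, each obtained by applying $m+1$ of the operators $r_j^*$ to a basis tensor of length $m$.

The coordinates of a tensor are extracted by products of the $r_j$. So the moduli of the coordinates of $\xi_m$ add up to at most $C^{m+1}$, where $C=C(q,n)$. The recursion $W(e_j\otimes f)=X_jW(f)-W(L_j^*f)$ shows that the Wick word of a basis tensor of length $k$ is a polynomial of degree $k$ whose coefficients have moduli adding up to at most $k!$. Finally, $\sum_m|q|^{m(m+1)/2}C^{m+1}(2m+1)!\,R^{2m+1}<\infty$ for every $R$.
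\end{proof}

From now on $X_1,\ldots,X_n$ are as in Theorem~\ref{mainW}(ii), $\xi$ is the conjugate variable of $X_1$, and $A=C^*(1,X_1,\ldots,X_n)\subset M$. We treat two cases together.
\begin{itemize}
\item[(C)] The $X_i$ are the $q$-Gaussians, and $\|\cdot\|_\bullet$ is the operator norm.
\item[(W)] The $X_i$ are arbitrary, and $\|\cdot\|_\bullet=\|\cdot\|_2$.
\end{itemize}

\begin{definition}[Divergence]
Put $C_1=C^*(1,X_1)$ and $C_2=C^*(1,X_2,\ldots,X_n)$, and let $\Pc$ be their algebraic free product. It acts on $A\odot A$ through the evaluation map $\Pc\to A$, which we omit from the notation. A derivation $\delta:\Pc\to A\odot A$ has \emph{divergence} $\eta\in A$ if
\[ (\tau\otimes\tau)(\delta P)=\tau(\eta P),\qquad P\in\Pc . \]
We write $\delta P=\sum P'\otimes P''$. For $a,b\in\Pc$ we define a new derivation by $\delta^{a\otimes b}P=\sum P'a\otimes bP''$, and we extend this linearly to $\delta^B$ for $B\in\Pc\odot\Pc$.
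\end{definition}

The next two lemmas are due to Voiculescu \cite{V5,V6}.

\begin{lemma}\label{twist}
If $\delta$ has divergence $\eta$, then $\delta^{a\otimes b}$ has divergence
\[ b\eta a-b\,(\tau\otimes\id)(\delta a)-(\id\otimes\tau)(\delta b)\,a . \]
\end{lemma}
\begin{proof}
Expand $\tau(\eta\,aPb)=(\tau\otimes\tau)(\delta(aPb))$ by the Leibniz rule.
\end{proof}

\begin{lemma}\label{liberation}
Let $\delta_0$ be the derivation with $\delta_0x=1\otimes x-x\otimes1$ for $x\in C_1$ and $\delta_0=0$ on $C_2$. Its divergence is $\jmath=X_1\xi-\xi X_1$.
\end{lemma}
\begin{proof}
If $P$ is a polynomial in the $X_i$ and $\partial P=\sum P'\otimes P''$, then $\delta_0P=\sum(P'\otimes X_1P''-P'X_1\otimes P'')$. Therefore
\[ (\tau\otimes\tau)(\delta_0P)=(\tau\otimes\tau)\big(\partial(PX_1-X_1P)\big)=\tau(\jmath P). \]
For a product of elements of $C_1$ and $C_2$, both sides are norm continuous in each factor.
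\end{proof}

If $C_1$ and $C_2$ are free, then $\jmath=0$. Thus $\jmath$ measures the failure of freeness.

\section{Description of the approach}

We shall find, inside $A$, a semicircular element $\hat s$ which can be rotated into a new free semicircular element $S$ while the generators of $A$ almost stay in place. The four steps are stated here and proved in the following sections.

\subsection{Step 1, flows on $A*\Sc_1$}
Let $\delta$ have divergence $\eta$. Define a derivation $D$ from the algebraic free product of $\Pc$ and $\mathbb{C}[S]$ to $A*\Sc_1$ by
\begin{equation}\label{D}
DP=\delta P\#S\quad(P\in\Pc),\qquad DS=-\eta .
\end{equation}
These are equations of motion in which $S$ is the momentum and $-\eta$ is the force.

\begin{proposition}\label{flow}
Assume that $D(P^*)=(DP)^*$ for $P\in\Pc$. Let $Y$ be a finite tuple from $C_1\cup C_2\cup\{S\}$ which contains $X_1,\ldots,X_n,S$, and assume that each $DY_i$ is analytic in $Y$. Then there is a one-parameter group $(\alpha_t)$ of automorphisms of $A*\Sc_1$ with $\frac{d}{dt}\alpha_t(x)=\alpha_t(Dx)$ in norm for every $*$-polynomial $x$ in $Y$.
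\end{proposition}

\subsection{Step 2, a long word: $c(w)\zeta\approx1$}
Let $\F_2$ be the free group on $\su,\sv$. Define $c:\F_2\to\mathbb{R}[\F_2]$ by
\[ c(\su)=1-\su,\qquad c(\sv)=0,\qquad c(gh)=c(g)+g\,c(h). \]
The coefficient of $g$ in $\zeta\in\mathbb{R}[\F_2]$ is written $\zeta_g$, and $\|\zeta\|_2^2=\sum_g\zeta_g^2$.

\begin{proposition}\label{word}
For every $\epsilon>0$ there are $w\in\F_2$ and $\zeta\in\mathbb{R}[\F_2]$ with $\|\zeta\|_2<\epsilon$ and $\|c(w)\zeta-1\|_2<\epsilon$.
\end{proposition}

\subsection{Step 3, asymptotic freeness: the force is small}
For unitaries $u,v$ we write $g(u,v)$ for the value of $g\in\F_2$ at $\su=u$, $\sv=v$.

\begin{proposition}\label{free}
Let $\zeta\in\mathbb{R}[\F_2]$. In both cases {\rm(C)} and {\rm(W)} there are sequences of unitaries $u_j\in C_1$ and $v_j\in C_2$ such that
\begin{enumerate}[\rm(a)]
\item $g(u_j,v_j)\to0$ weakly for every $g\neq1$;
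\item $\displaystyle\limsup_j\Big\|\sum_g\zeta_g\,g(u_j,v_j)^{-1}\,\jmath\;g(u_j,v_j)\Big\|_\bullet\le2\|\jmath\|\,\|\zeta\|_2$.
\end{enumerate}
\end{proposition}

\subsection{Step 4, rotation and intertwining: $A_q\simeq A_q*\Sc_\infty$}
The first three steps combine as follows.

\begin{theorem}\label{rotation}
For every $\epsilon>0$ there are an automorphism $\gamma$ of $A*\Sc_1$ and a semicircular element $\hat s\in A$ such that $\gamma$ fixes $X_2,\ldots,X_n$ and
\[ \|\gamma(X_1)-X_1\|<\epsilon,\qquad\|\gamma(S)+\hat s\|_\bullet<\epsilon . \]
\end{theorem}

An approximate intertwining then gives Theorems \ref{mainC} and \ref{mainW}.

\section{Trace preserving flows}

\begin{lemma}\label{invariant}
The derivation \eqref{D} satisfies $\tau\circ D=0$.
\end{lemma}
\begin{proof}
Extend $\delta$ by $\delta S=0$. We claim that $(\tau\otimes\tau)(\delta P)=\tau(\eta P)$ still holds. It suffices to take for $P$ an alternating product of centered elements of $\Pc$ and $\mathbb{C}[S]$ with at least one factor from $\mathbb{C}[S]$. By freeness such a product is orthogonal to $A$, so $\tau(\eta P)=0$. In each term of $\delta P$ one leg is a product of the same kind multiplied by an element of $A$, so $(\tau\otimes\tau)(\delta P)=0$. This proves the claim.

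Let $\partial_S$ be the derivation with $\partial_SS=1\otimes1$ and $\partial_SA=0$. The semicircle law satisfies $\tau(Sx)=(\tau\otimes\tau)(\partial_Sx)$ for $x\in\mathbb{C}[S]$. By the same argument this holds on the algebra generated by $A$ and $S$.

The functional $\tau\circ D$ vanishes on $\Pc$ and on commutators. So it remains to consider $P=P_1SP_2S\cdots P_mS$ with $P_i\in\Pc$. Reading indices cyclically,
\[ \tau(DP)=\sum_i\sum\tau(S\cdot P_i''SP_{i+1}\cdots SP_i')-\sum_j\tau(\eta\cdot P_{j+1}S\cdots SP_j). \]
Apply the formula for $\tau(Sx)$ in the first sum and the formula for $\tau(\eta x)$ in the second. Each of them becomes
\[ \sum_{i,j}\sum\tau(P_i''S\cdots SP_j)\,\tau(P_{j+1}S\cdots SP_i'), \]
where the first factor is $\tau(P_i'')$ if $j=i$, and the second is $\tau(P_i')$ if $j+1=i$. Hence they cancel.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flow}]
We exponentiate $D$ by power series, as in \cite{Vcyc}. The identity $\tau(\eta P)=\tau(S\,DP)$ for $P\in\Pc$ shows that $\eta=\eta^*$. So $D$ is a $*$-derivation.

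Choose $R$ with $R_i>\|Y_i\|$, and series $F_i$ with $DY_i=F_i(Y)$ and $\|F_i\|_R<\infty$. Let $\mathcal D$ be the formal $*$-derivation with $\mathcal Dt_i=F_i$. For $0<\theta<\theta'\le1$ the inequality $k\theta^{k-1}(\theta'-\theta)\le\theta'^k$ gives
\[ \|\mathcal DG\|_{\theta R}\le\frac{C}{\theta'-\theta}\|G\|_{\theta'R},\qquad C=\max_i\|F_i\|_R/R_i . \]
Dividing $[\theta,\theta']$ into $k$ equal parts we obtain
\[ \|\mathcal D^kG\|_{\theta R}\le\Big(\frac{Ck}{\theta'-\theta}\Big)^k\|G\|_{\theta'R}. \]
Fix $\theta<\theta'<1$ with $\theta R_i>\|Y_i\|$ for all $i$. For $|t|$ small the series $e^{t\mathcal D}$ converges and defines a bounded $*$-homomorphism from the norm $\|\cdot\|_R$ to $\|\cdot\|_{\theta'R}$, and also from $\|\cdot\|_{\theta'R}$ to $\|\cdot\|_{\theta R}$.

By Lemma~\ref{invariant} and continuity, $\tau((\mathcal DG)(Y))=0$ whenever $\|G\|_{\theta'R}<\infty$. So $\tau((e^{t\mathcal D}P)(Y))=\tau(P(Y))$ for all $*$-polynomials $P$. Since $\tau$ is faithful, $\|x\|=\lim_p\tau((x^*x)^p)^{1/2p}$. Hence $\alpha_t(P(Y))=(e^{t\mathcal D}P)(Y)$ is well defined and extends to an isometric trace preserving endomorphism of $A*\Sc_1$. By continuity the same formula holds for series with $\|G\|_{\theta'R}<\infty$. It follows that $\alpha_s\alpha_t=\alpha_{s+t}$ for small $s,t$. Thus the $\alpha_t$ are automorphisms, and they extend to a one-parameter group. The differential equation holds at $t=0$, and therefore at every $t$.
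\end{proof}

\section{A long word}

In this section we work in $L(\F_2)$. For $m\ge2$ put
\[ p_0=1,\qquad p_j=\su\sv^{m}\,\su\sv^{m^2}\cdots\su\sv^{m^j},\qquad w=p_m,\qquad\Pi=p_0+\cdots+p_{m-1}. \]
The cocycle identity gives $c(w)=\Pi(1-\su)$.

\begin{lemma}\label{prefix}
If $0=l_0<l_1<\cdots<l_r$ and $l_h-l_{h-1}\ge2$ for all $h$, then $p_{l_1},\ldots,p_{l_r}$ freely generate a free group.
\end{lemma}
\begin{proof}
It suffices to prove this for the elements $y_h=p_{l_{h-1}}^{-1}p_{l_h}=\su z_h$. The positive word $z_h$ contains the letter $\su$, and it begins and ends with powers of $\sv$. The exponents of these powers are different for different $h$. In a reduced word in the $y_h^{\pm1}$, cancellation occurs only at junctions $z_hz_{h'}^{-1}$ and $z_h^{-1}z_{h'}$ with $h\neq h'$. At each such junction a nonzero power of $\sv$ remains. So no letter $\su$ inside any $z_h$ cancels.
\end{proof}

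\begin{lemma}\label{poisson}
As $m\to\infty$, the distribution of $\Pi^*\Pi/m$ converges to the free Poisson law of parameter $1$.
\end{lemma}
\begin{proof}
The number $\tau((\Pi^*\Pi)^r)$ counts the solutions of $p_{i_1}^{-1}p_{j_1}\cdots p_{i_r}^{-1}p_{j_r}=1$. The total exponent of $\sv$ must vanish, so $\sum_hm^{i_h}=\sum_hm^{j_h}$. For $m>r$ this forces $(j_h)$ to be a permutation of $(i_h)$.

Apart from $O(m^{r-1})$ such tuples, the numbers $0,i_1,\ldots,i_r$ are at mutual distance at least $2$. By Lemma~\ref{prefix} the product is then trivial exactly when equal indices form a noncrossing pairing. Hence $m^{-r}\tau((\Pi^*\Pi)^r)$ tends to the $r$-th Catalan number.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{word}]
Put $x=c(w)$. The submultiplicativity of singular values gives, for $K,\kappa>0$,
\[ \tau\big(1_{[0,K\kappa)}(|x|)\big)\le\tau\big(1_{[0,K)}(|\Pi|)\big)+\tau\big(1_{[0,\kappa)}(|1-\su|)\big). \]
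The last term tends to $0$ with $\kappa$. For fixed $K$ the first term on the right tends to $0$ as $m\to\infty$, because the free Poisson law of parameter $1$ has no atom at $0$. So $|x|$ tends to infinity in measure, and so does $|x^*|$.

Therefore $\zeta=x^*(1+xx^*)^{-1}$ and $1-x\zeta=(1+xx^*)^{-1}$ both tend to $0$ in $\|\cdot\|_2$. Fix a large $m$. The element $\zeta$ is a norm limit of real polynomials in $x$ and $x^*$, so it can be replaced by an element of $\mathbb{R}[\F_2]$.
\end{proof}

\section{Asymptotic freeness in the Fock representation}

In this section we prove Proposition~\ref{free} in case (C). The projections that we use are built from the creation operators. The final estimate is the averaging argument of Powers \cite{Powers}.

Put $[k]=(1-q^k)/(1-q)$ and $[k]!=[1]\cdots[k]$. Let $i\in\{1,2\}$. The relation $L_i^*L_i^k=[k]L_i^{k-1}+q^kL_i^kL_i^*$ shows that the spaces $L_i^k(\ker L_i^*)$ are mutually orthogonal, and that $\|L_i^kf\|^2=[k]!\,\|f\|^2$ for $f\in\ker L_i^*$. They span $\Fock$, by induction on the degree. Thus
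\begin{equation}\label{wold}
\Fock\simeq\ell^2(\mathbb{N}_0)\otimes\ker L_i^*,
\end{equation}
and $L_i$ acts on the first factor as the shift with weights $[1]^{1/2},[2]^{1/2},\ldots$. Let $Q_{i,m}$ be the projection onto $\bigoplus_{k\ge m}L_i^k(\ker L_i^*)$. Let $E_i$ be the trace preserving conditional expectation of $M_q$ onto $W^*(X_i)$.

\begin{lemma}\label{corners}
For $x\in A_q$ we have, as $m\to\infty$,
\[ \|Q_{1,m}\,x\,Q_{2,m}\|\to0,\qquad\|Q_{i,m}(x-E_ix)Q_{i,m}\|\to0 . \]
\end{lemma}
\begin{proof}
By \eqref{wold},
\[ \|L_i^k\|^2=\sup_{h\ge0}\,[h+1]\cdots[h+k]\le C^2[k]!,\qquad C^2=\prod_{h\ge1}\frac{1+|q|^h}{1-|q|^h}. \]
For $l\neq i$ we have $L_l^*L_i^k=q^kL_i^kL_l^*$. So the restriction of $L_l^*$ to $L_i^k(\ker L_i^*)$ has norm at most $C\|L_l\|\,|q|^k$. Summing over $k\ge m$ gives
\begin{equation}\label{decay}
\|L_l^*Q_{i,m}\|\to0\qquad(l\neq i).
\end{equation}
The operator $L_1^*L_1$ is invertible, and $Q_{1,m}=Q_{1,m}L_1(L_1^*L_1)^{-1}L_1^*$ for $m\ge1$. Hence $\|Q_{1,m}Q_{2,m'}\|\to0$ as $m,m'\to\infty$.

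Now $L_i^*$ maps the range of $Q_{i,m}$ into that of $Q_{i,m-1}$. Let $V$ be a product of $p\ge0$ annihilation operators. If one of them differs from $L_i^*$, then $\|VQ_{i,m}\|\to0$ by \eqref{decay}. Otherwise $VQ_{i,m}=Q_{i,m-p}VQ_{i,m}$. So for two such products $V,V'$ we get $\|Q_{i,m}V^*V'Q_{i',m}\|\to0$, unless $i=i'$ and all factors of $V$ and $V'$ equal $L_i^*$.

The map $E_i$ fixes the Wick words of the tensors $e_i^{\otimes k}$ and annihilates those of all other basis tensors. This proves the lemma for Wick words of basis tensors, and they span a dense subspace of $A_q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{free} in case {\rm(C)}]
Since $X_i$ has an atomless distribution, $C^*(1,X_i)$ contains a Haar unitary $z_i$. In \eqref{wold} it acts on the first factor, and its powers tend weakly to $0$. The projection $1-Q_{i,m}$ is a finite rank projection in the first factor. So we can choose a power $u_m$ of $z_1$ and a power $v_m$ of $z_2$ such that for all $k\neq0$
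\[ \|(1-Q_{1,m})u_m^k(1-Q_{1,m})\|<\frac1m,\qquad\|(1-Q_{2,m})v_m^k(1-Q_{2,m})\|<\frac1m . \]
Let $Q_1,Q_2,u,v$ be the images of these sequences in the quotient of $\ell^\infty(\mathbb{N},\mathbb{B}(\Fock))$ by the norm null sequences. We write $g$ for $g(u,v)$.

By Lemma~\ref{corners}, $Q_1Q_2=0$. Put $P=1-Q_1-Q_2$. For $k\ne0$ we have
\[ u^k(1-Q_1)=Q_1u^k(1-Q_1),\qquad v^k(1-Q_2)=Q_2v^k(1-Q_2). \]
By induction on the number of syllables, $gP=Q_igP$ for $g\neq1$, where $i$ corresponds to the first letter of $g$. Hence
\[ PgP=0\qquad(g\neq1). \]
Since $Q_{i,m}$ vanishes on tensors of length less than $m$, this gives (a).

We have $E_1\jmath=[X_1,E_1\xi]=0$. Also $E_2\jmath=0$, because $\delta_0$ vanishes on $C_2$. Lemma~\ref{corners}, applied to $\jmath$ and $\jmath^*$, now gives $(1-P)\jmath(1-P)=0$. So $\jmath=P\jmath+(1-P)\jmath P$. The projections $g^{-1}Pg$ are mutually orthogonal. Therefore the elements $g^{-1}P\jmath g$ have orthogonal ranges, and so do the adjoints of the elements $g^{-1}(1-P)\jmath Pg$. Each family contributes at most $\|\jmath\|\,\|\zeta\|_2$ to the norm in (b).
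\end{proof}

\section{Asymptotic freeness from a conjugate variable}

In this section we prove Proposition~\ref{free} in case (W). We write $X=X_1$.

\begin{lemma}\label{density}
The distribution $\mu$ of $X$ has a density $\rho\in L^2(\mathbb{R})$.
\end{lemma}
\begin{proof}
This is well known, and the proof is short. Let $G(z)=\tau((z-X)^{-1})$, and let $h(X)$ be the conditional expectation of $\xi$ onto $W^*(X)$. For large $|z|$ the definition of $\xi$ gives $G(z)^2=\int h(x)(z-x)^{-1}d\mu(x)$. By analytic continuation this holds for all nonreal $z$. Taking imaginary parts we get $|\operatorname{Re}G|\le\|\xi\|/2$. Since $G(z)=O(1/|z|)$ at infinity, the functions $\operatorname{Re}G(\cdot+i\kappa)$, $\kappa>0$, are bounded in $L^2(\mathbb{R})$. The Hilbert transform is isometric, so the same is true of the imaginary parts.
\end{proof}

The computation in Lemma~\ref{twist} applies to $\partial$. It shows that $\partial$ is a well defined closable operator from $L^2(M)$ to $L^2(M)\otimes L^2(M)$. Let $\bar\partial$ be its closure. The bounded elements in the domain of the closure of a real derivation form a $*$-algebra on which the Leibniz rule holds, see \cite{DL} and \cite[Section 2]{DI}. Consequently
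\[ N=\{x\in M\cap\operatorname{dom}\bar\partial:\ \bar\partial x=0\} \]
is a von Neumann subalgebra containing $C_2$. The identity $\tau(\xi x)=(\tau\otimes\tau)(\bar\partial x)$ holds on the whole domain.

Fix a free ultrafilter $\omega$ on $\mathbb{N}$. The conditional expectation $E_M:M^\omega\to M$ sends a bounded sequence to its weak limit along $\omega$.

\begin{lemma}\label{AF}
Let $x_1,\ldots,x_r\in M\ominus N$ and $y_0,\ldots,y_r\in N^\omega\ominus N$. Then
\[ E_M(y_0x_1y_1\cdots x_ry_r)=0 . \]
\end{lemma}
\begin{proof}
We use induction on $r$, the case $r=0$ being clear. By Kaplansky's theorem we may assume that $x_i=P_i-E_N(P_i)$ with $P_i$ a polynomial. Then $\bar\partial x_i=\sum P_i'\otimes P_i''$ is a finite sum. Represent each $y_i$ by a bounded sequence in $N$, and let $(Z_j)$ be the resulting sequence for the product. Then $\bar\partial Z_j$ is the $j$-th term of
\[ \sum_i\sum(y_0x_1\cdots y_{i-1}P_i')\otimes(P_i''y_i\cdots x_ry_r). \]
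This tends weakly to $0$ by the induction hypothesis. The graph of $\bar\partial$ is weakly closed, so the weak limit $Z$ of $(Z_j)$ lies in $N$.

Put $y=y_rZ^*y_0\in N^\omega$. Then $\|Z\|_2^2=\tau(x_1y_1\cdots y_{r-1}x_r\,y)$. If $r=1$, this vanishes because $x_1\perp N^\omega$. If $r\ge2$, write $y=E_N(y)+y'$ with $y'\in N^\omega\ominus N$. The first part contributes $0$ because $E_M(y_1x_2\cdots y_{r-1})=0$. The second contributes $0$ because $E_M(y_1x_2\cdots x_ry')=0$.
\end{proof}

\begin{lemma}\label{mean}
$\displaystyle\lim_{T\to\infty}\frac1T\int_0^T\|E_N(e^{iLX})\|_2^2\,dL=0$.
\end{lemma}
\begin{proof}
Put $y_L=e^{iLX}E_N(e^{-iLX})$, so that $\|y_L\|\le1$ and $\tau(y_L)=\|E_N(e^{iLX})\|_2^2$. In the basic construction $\langle M,e_N\rangle$, with its canonical trace $\Tr$,
\[ \tau(y_Lx)=\Tr(e^{iLX}e_Ne^{-iLX}\cdot e_Nx),\qquad x\in M . \]
By the mean ergodic theorem in $L^2(\Tr)$, the means of $e^{iLX}e_Ne^{-iLX}$ over $[0,T]$ and over $[-T,0]$ have a common limit $z$. It is positive and commutes with $X$. So the two means of $y_L$ have a common weak limit $y$. For $f\ge0$ we have $\tau(yf(X))=\Tr(f(X)ze_N)\ge0$. Hence the conditional expectation of $y$ onto $W^*(X)$ is $h(X)$ with $h\ge0$.

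Since $\bar\partial(e^{iLX})=i\int_0^Le^{isX}\otimes e^{i(L-s)X}ds$ and $\bar\partial$ vanishes on $N$,
\begin{equation}\label{SD}
\tau(\xi y_L)=i\int_0^L\tau(e^{isX})\,\tau(e^{-isX}y_L)\,ds .
\end{equation}
By Lemma~\ref{density} and Plancherel's theorem, for any contraction $x\in M$ the function $s\mapsto\tau(e^{-isX}x)$ has $L^2$-norm at most $\sqrt{2\pi}\|\rho\|_2$. So the functionals $x\mapsto\int_0^L\tau(e^{isX})\tau(e^{-isX}x)ds$ converge in norm to normal functionals as $L\to\pm\infty$. Averaging \eqref{SD} over positive and over negative $L$ gives
\[ i\int_0^{\infty}\tau(e^{isX})\tau(e^{-isX}y)\,ds=\tau(\xi y)=-i\int_{-\infty}^0\tau(e^{isX})\tau(e^{-isX}y)\,ds . \]
The integral over the whole line therefore vanishes. By Plancherel's theorem it equals $2\pi\int h\rho^2$. So $h=0$ almost everywhere for $\mu$, and $\tau(y)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{free} in case {\rm(W)}]
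Since $X_2$ has no atoms, there is a Haar unitary $z\in C_2$. Put $v=(z^j)_j\in N^\omega$. All nonzero powers of $v$ are orthogonal to $N$. Put $u=e^{iLX}$, and write $g$ for $g(u,v)\in M^\omega$. Fix an integer $K$ which is at least twice the length of every word in the support of $\zeta$, and put
\[ \epsilon(L)=\sum_{0<|k|\le K}\|E_N(u^k)\|_2 . \]
By Lemma~\ref{mean} the mean of $\epsilon(L)$ over $[0,T]$ tends to $0$.

The proof of Lemma~\ref{liberation} remains valid with $N$ in place of $C_2$. For $y\in N$ it gives
\[ \tau(\jmath\,u^{-k}yu^k)=\tau(u^{-k}y)\tau(u^k)-\tau(u^{-k})\tau(yu^k). \]
Hence $\|E_N(u^k\jmath u^{-k})\|_2\le\epsilon(L)$ for $|k|\le K$, including $k=0$.

Let $g$ have length at most $K$ and not be a power of $\su$. Write
\[ g=u^{k_0}y_0u^{k_1}y_1\cdots u^{k_r}y_ru^{k_{r+1}}, \]
where the $y_i$ are nonzero powers of $v$ and $k_1,\ldots,k_r\neq0$. In $g$ and in $g\jmath g^{-1}$, replace $u^{\pm k_1},\ldots,u^{\pm k_r}$ and $u^{k_{r+1}}\jmath u^{-k_{r+1}}$ by their components orthogonal to $N$. Lemma~\ref{AF} then gives
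\begin{equation}\label{small}
\|E_M(g)\|_2+\|E_M(g\jmath g^{-1})\|_2\le C\epsilon(L),
\end{equation}
where $C$ depends only on $K$ and $\|\jmath\|$. For the remaining words $\su^k$, $k\neq0$, note that $u^k\jmath u^{-k}=\frac{1}{ik}\frac{d}{dL}(u^k\xi u^{-k})$. So its mean over $[0,T]$ tends to $0$.

Consequently, the mean over $[0,T]$ of
\[ \Phi(L)=\Big\|\sum_g\zeta_g\,g^{-1}\jmath g\Big\|_2^2=\sum_{g,h}\zeta_g\zeta_h\,\tau\big(\jmath^*\,(hg^{-1})\,\jmath\,(hg^{-1})^{-1}\big) \]
tends to $\|\zeta\|_2^2\|\jmath\|_2^2$. Since $\Phi\ge0$, there are arbitrarily large $L$ for which $\Phi(L)<\|\zeta\|_2^2\|\jmath\|_2^2+1/K$ and $\epsilon(L)$ is as small as we wish. Moreover $u^k\to0$ weakly as $L\to\infty$ for $k\neq0$, by Lemma~\ref{density} and the Riemann-Lebesgue lemma.

Together with \eqref{small}, this shows that for such an $L$ and for $\omega$-most $j$ the pair $(u,z^j)$ satisfies (b) up to a small error. It also satisfies (a) up to a small error, for words of length at most $K$ and any prescribed finite set of test vectors. As $L^2(M)$ is separable, letting $K\to\infty$ gives the required sequences.
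\end{proof}

\section{Approximation of rotation}

\begin{lemma}\label{kernel}
For every $\epsilon>0$ there is a real polynomial $B$ with $B(x,y)=-B(y,x)$ such that for all $x\in[-2,2]$
\[ \int\big|1-(y-x)B(x,y)\big|^2d\sigma(y)<\epsilon^2,\qquad\Big|x+2\int B(x,y)\,d\sigma(y)\Big|<\epsilon . \]
\end{lemma}
\begin{proof}
First take $B(x,y)=(y-x)/((x-y)^2+\kappa^2)$. The density of $\sigma$ is at most $1/\pi$, so the first integral is at most $\kappa$. Further, $-2\int B(x,y)d\sigma(y)=2\operatorname{Re}G(x+i\kappa)$, where $G(z)=(z-\sqrt{z^2-4})/2$ is the Cauchy transform of $\sigma$. This tends to $x$ uniformly on $[-2,2]$ as $\kappa\to0$. Fix a small $\kappa$ and approximate $B$ uniformly on $[-2,2]^2$ by antisymmetric polynomials.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rotation}]
We obtain the estimates with $10\epsilon$ in place of $\epsilon$.

\emph{Choices.} Take $B$ from Lemma~\ref{kernel}, and write $B(x,y)=\sum_l\phi_l(x)\psi_l(y)$ with real polynomials $\phi_l,\psi_l$. Put $\Lambda=\sum_l\|\phi_l\|_\infty\|\psi_l\|_\infty$, the norms being taken on $[-2,2]$. Choose $\epsilon'>0$ with
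\[ \Lambda\epsilon'\,(8+4\|X_1\|+2\|\jmath\|)<\epsilon . \]
By Proposition~\ref{word} there are $w$ and $\zeta$ such that $\|\zeta\|_2<\epsilon'$ and $\|\chi-1\|_2<\epsilon'$, where $\chi=c(w)\zeta$. Take $u_j,v_j$ from Proposition~\ref{free}. We suppress $j$ and write $g$ for $g(u_j,v_j)\in\Pc$. The symbol $o(1)$ denotes a term which tends to $0$ in norm as $j\to\infty$. All sums below are finite, and their index sets do not depend on $j$.

Since $X_2$ has no atoms, some continuous function $s$ of $X_2$ has distribution $\sigma$. Put
\[ \hat s=wsw^{-1}. \]
For a polynomial $\phi$ and $g\neq1$, Proposition~\ref{free}(a) gives
\begin{equation}\label{orth}
\tau(g\,\phi(\hat s))=\tau(w^{-1}gw\,\phi(s))\to0 .
\end{equation}

\emph{The derivation.} For $f\in\mathbb{R}[\F_2]$ put $\tilde f=\sum_gf_g\,g\otimes g^{-1}$. Define
\[ \delta_1=\delta_0^{\,\tilde\zeta},\qquad\delta=\delta_1^{\,\tilde B},\qquad\text{where }\tilde B=\sum_l\phi_l(\hat s)\otimes\psi_l(\hat s). \]
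By Lemmas \ref{twist} and \ref{liberation} these derivations have divergences $\eta_1$ and $\eta$, which are $*$-polynomials in $u_j,v_j,s,\jmath$.

Let $D$ be associated with $\delta$ by \eqref{D}. Put $T=\tilde B\#S$ and $H=\tilde\zeta\#T$. Then $Dx=[H,x]$ on $C_1$ and $D=0$ on $C_2$. Both $T$ and $H$ are skew-adjoint, because $B$ is real and antisymmetric and $\zeta$ is real. So Proposition~\ref{flow} applies with $Y=(X_1,\ldots,X_n,u_j,v_j,s,S)$. It yields a flow $(\alpha_t)$ which fixes $X_2,\ldots,X_n$.

By the definition of $c$ and induction on the length of $g$,
\begin{equation}\label{cocycle}
\delta_0(g)=\sum_hc(g)_h\;h\otimes h^{-1}g .
\end{equation}
Hence $\delta_1(w)=\tilde\chi w$. Since $\delta_1(s)=0$, for every polynomial $\phi$
\begin{equation}\label{inner}
\delta_1(\phi(\hat s))=\tilde\chi\,\phi(\hat s)-\phi(\hat s)\,\tilde\chi .
\end{equation}
In particular $D\hat s=[\tilde\chi\#T,\hat s]$.

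\emph{The velocities of $X_1$ and $\hat s$.} Let $f\in\mathbb{R}[\F_2]$. Apply \eqref{khin} to
\[ \sum_gf_g\,g\phi_l(\hat s)\,S\,\psi_l(\hat s)g^{-1}. \]
By \eqref{orth} the off-diagonal terms on the right of \eqref{khin} are $o(1)$. Summing over $l$ we get
\[ \|\tilde f\#T\|\le2\Lambda\|f\|_2+o(1). \]
With $f=\zeta$ this gives $\|DX_1\|\le4\|X_1\|\Lambda\epsilon'+o(1)$. With $f=\chi-1$ it gives $\|D\hat s-[T,\hat s]\|\le8\Lambda\epsilon'+o(1)$.

Next, $S-[T,\hat s]$ is obtained from the symmetric polynomial $1-(y-x)B(x,y)$ by letting $x$ act on $S$ as left multiplication by $\hat s$, and $y$ as right multiplication by $\hat s$. By \eqref{khin} and Lemma~\ref{kernel} its norm is at most $2\epsilon$. So for large $j$
\begin{equation}\label{vel}
\|DX_1\|<\epsilon,\qquad\|D\hat s-S\|<3\epsilon .
\end{equation}

\emph{The force.} By \eqref{cocycle} and \eqref{orth},
\begin{align*}
g^{-1}(\tau\otimes\id)(\delta_0g)&=c(g)_1\cdot1+o(1),\\
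(\id\otimes\tau)(\delta_0g^{-1})\,g&=c(g^{-1})_{g^{-1}}\cdot1+o(1).
\end{align*}
The two scalars add up to $0$, because $c(g^{-1})=-g^{-1}c(g)$. So Lemma~\ref{twist} gives
\[ \eta_1=\sum_g\zeta_g\,g^{-1}\jmath g+o(1). \]
By Proposition~\ref{free}(b), $\|\eta_1\|_\bullet\le2\|\jmath\|\epsilon'+o(1)$.

Let $\chi_1$ be the coefficient of $1$ in $\chi$. By \eqref{inner} and \eqref{orth}, for $x=\phi(\hat s)$,
\[ (\tau\otimes\id)(\delta_1x)=\chi_1(x-\tau(x))+o(1),\qquad(\id\otimes\tau)(\delta_1x)=\chi_1(\tau(x)-x)+o(1). \]
A second application of Lemma~\ref{twist} now gives
\begin{align*}
\eta&=\sum_l\psi_l(\hat s)\,\eta_1\,\phi_l(\hat s)+\chi_1\sum_l\big(\tau(\phi_l(\hat s))\psi_l(\hat s)-\tau(\psi_l(\hat s))\phi_l(\hat s)\big)+o(1)\\
&=\sum_l\psi_l(\hat s)\,\eta_1\,\phi_l(\hat s)-2\chi_1\int B(\hat s,y)\,d\sigma(y)+o(1).
\end{align*}
Since $|\chi_1-1|<\epsilon'$, Lemma~\ref{kernel} yields
\[ \|\eta-\hat s\|_\bullet\le2\Lambda\|\jmath\|\epsilon'+2\Lambda\epsilon'+\epsilon+o(1). \]
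So for large $j$
\begin{equation}\label{force}
\|\eta-\hat s\|_\bullet<2\epsilon .
\end{equation}

\emph{The rotation.} Fix $j$ for which \eqref{vel} and \eqref{force} hold. We have
\[ \frac{d}{dt}\,\alpha_t(\sin t\;S-\cos t\;\hat s)=\alpha_t\big(\cos t\,(S-D\hat s)+\sin t\,(\hat s-\eta)\big). \]
The right side has $\|\cdot\|_\bullet$-norm at most $5\epsilon$. Put $\gamma=\alpha_{\pi/2}$ and integrate over $[0,\pi/2]$. This gives $\|\gamma(S)+\hat s\|_\bullet<10\epsilon$. Likewise $\|\gamma(X_1)-X_1\|<2\epsilon$ by \eqref{vel}.
\end{proof}

\section{$A_q\simeq A_q*\Sc_\infty$}

Put $\mathcal B=A*\Sc_\infty$. Its automorphisms are isometric for $\|\cdot\|_\bullet$.

\begin{lemma}\label{absorb}
Let $F\subset A$ and $G\subset\mathcal B$ be finite sets, and let $\epsilon>0$. There is an automorphism $\gamma$ of $\mathcal B$ which fixes $X_2,\ldots,X_n$ and satisfies
\[ \|\gamma(a)-a\|<\epsilon\quad(a\in F),\qquad\inf_{a\in A}\|\gamma(b)-a\|_\bullet<\epsilon\quad(b\in G). \]
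\end{lemma}
\begin{proof}
We claim that for every $m$ and $\epsilon'>0$ there are $s_1,\ldots,s_m\in A$ of norm at most $2$, and an automorphism $\gamma$ fixing $X_2,\ldots,X_n$ and all $S_k$ with $k>m$, such that
\[ \|\gamma(X_1)-X_1\|<\epsilon',\qquad\|\gamma(S_k)-s_k\|_\bullet<\epsilon'\quad(k\le m). \]
Suppose that $\gamma$ works for $m-1$. Apply Theorem~\ref{rotation} to $A*C^*(1,S_m)$, and extend the resulting automorphism $\gamma'$ by the identity on the other $S_k$. If $\gamma'$ moves $X_1$ sufficiently little, then it moves $s_1,\ldots,s_{m-1}$ as little as we wish. So $\gamma'\gamma$ works for $m$, with $s_m=-\hat s$. This proves the claim.

To prove the lemma we may assume that $F$ consists of polynomials in the $X_i$, and that $G$ consists of polynomials in the $X_i$ and $S_1,\ldots,S_m$. The claim gives $\|\gamma(P(X,S))-P(X,s)\|_\bullet\le C_P\epsilon'$, with $C_P$ depending only on $P$ and the norms $\|X_i\|$. For $P\in F$ the same bound holds in the operator norm.
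\end{proof}

\begin{proof}[Proof of Theorems \ref{mainC} and \ref{mainW}]
We use Elliott's one-sided approximate intertwining, in the form of \cite[Proposition 2.3.5]{Rordam} with automorphisms in place of unitaries. Let $(a_k)$ and $(b_k)$ be norm dense sequences in $A$ and $\mathcal B$, with $a_1=X_1$. Fix $\epsilon>0$ and put $\beta_0=\id$. We construct automorphisms $\beta_m$ of $\mathcal B$ and elements $d_{m,k}\in A$, $k\le m$, by induction.

Apply Lemma~\ref{absorb} with tolerance $2^{-m}\epsilon$ to
\[ F=\{a_1,\ldots,a_m\}\cup\{d_{l,k}:k\le l<m\},\qquad G=\beta_{m-1}^{-1}(\{b_1,\ldots,b_m\}), \]
and put $\beta_m=\beta_{m-1}\gamma^{-1}$. Then $\|\beta_m(a)-\beta_{m-1}(a)\|<2^{-m}\epsilon$ for $a\in F$. Moreover there are $d_{m,k}\in A$ with $\|\beta_m(d_{m,k})-b_k\|_\bullet<2^{-m}\epsilon$ for $k\le m$.

Thus $\beta_m$ converges pointwise in norm on $A$ to a trace preserving embedding $\beta:A\to\mathcal B$. It fixes $X_2,\ldots,X_n$ and moves $X_1$ by less than $\epsilon$. Also
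\[ \|\beta(d_{m,k})-b_k\|_\bullet<2^{1-m}\epsilon\qquad(k\le m), \]
so the range of $\beta$ is dense for $\|\cdot\|_\bullet$.

In case (C), which is available by Proposition~\ref{MS}, it follows that $\beta$ is onto. This is Theorem~\ref{mainC}. In case (W), $\beta$ extends to an embedding of $M$ into $M*\Sc_\infty''=M*L(\F_\infty)$. Its range is a von Neumann subalgebra which is dense for $\|\cdot\|_2$, so it is the whole algebra. This proves that (ii) implies (i) in Theorem~\ref{mainW}.

Conversely, (i) implies that $M$ is diffuse and that $M\simeq M*W^*(S)$. Take $X_1=S$. For $X_2,\ldots,X_n$ take self-adjoint generators of the first free factor, with $X_2$ atomless. Then $X_1$ is its own conjugate variable, as we saw in the proof of Lemma~\ref{invariant}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) By Dykema's computation of free products \cite{Dykema}, $L(\F_\infty)*Q\simeq L(\F_\infty)$.

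(b) If $M*Q\simeq L(\F_\infty)$, then
\[ M\simeq M*L(\F_\infty)\simeq M*(Q*M)*(Q*M)*\cdots\simeq(M*Q)*(M*Q)*\cdots\simeq L(\F_\infty). \]

(c) The algebra $M\simeq M*L(\F_\infty)$ is a $\mathrm{II}_1$ factor. The relative commutant of a diffuse free factor is contained in that free factor \cite{Popa}. So a unitary implementing $\id*\alpha$ on $M*L(\F_\infty)$ is a scalar, and then $\alpha=\id$.
\end{proof}

Since $\Sc_\infty*\Sc_m\simeq\Sc_\infty$, Theorem~\ref{mainC} also shows that adjoining any number of free semicircular generators leaves a $q$-Gaussian algebra unchanged.

\begin{corollary}
For $|q|<1$, $2\le n<\infty$ and $1\le m\le\infty$,
\[ A_q\simeq A_q*\Sc_m . \]
\end{corollary}

\begin{thebibliography}{99}

\bibitem{AJW}
Amrutam, T., Jekel, D., Wasilewski, M.: Simplicity of $q$-Gaussian $C^*$-algebras. arXiv:2606.10723 (2026)

\bibitem{Avsec}
Avsec, S.: Strong solidity of the $q$-Gaussian algebras for all $-1<q<1$. arXiv:1110.4918 (2011)

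\bibitem{BKS}
Bo\.zejko, M., K\"ummerer, B., Speicher, R.: $q$-Gaussian processes: non-commutative and classical aspects. Comm. Math. Phys. \textbf{185}, 129--154 (1997)

\bibitem{BS}
Bo\.zejko, M., Speicher, R.: An example of a generalized Brownian motion. Comm. Math. Phys. \textbf{137}, 519--531 (1991)

\bibitem{DI}
Dabrowski, Y., Ioana, A.: Unbounded derivations, free dilations, and indecomposability results for $\mathrm{II}_1$ factors. Trans. Amer. Math. Soc. \textbf{368}, 4525--4560 (2016)

\bibitem{DL}
Davies, E.B., Lindsay, J.M.: Non-commutative symmetric Markov semigroups. Math. Z. \textbf{210}, 379--411 (1992)

\bibitem{DY}
Ding, C., Yang, Z.: Non-isomorphism of $q$-Gaussian von Neumann algebras in infinite variables. arXiv:2609.07052 (2026)

\bibitem{Dykema}
Dykema, K.: Free products of hyperfinite von Neumann algebras and free dimension. Duke Math. J. \textbf{69}, 97--119 (1993)

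\bibitem{DN}
Dykema, K., Nica, A.: On the Fock representation of the $q$-commutation relations. J. Reine Angew. Math. \textbf{440}, 201--212 (1993)

\bibitem{GS}
Guionnet, A., Shlyakhtenko, D.: Free monotone transport. Invent. Math. \textbf{197}, 613--661 (2014)

\bibitem{JSW}
J{\o}rgensen, P.E.T., Schmitt, L.M., Werner, R.F.: $q$-canonical commutation relations and stability of the Cuntz algebra. Pacific J. Math. \textbf{165}, 131--151 (1994)

\bibitem{KP}
Klisse, M., Pagliero, M.: A new characterisation of selflessness. arXiv:2610.32395 (2026)

\bibitem{Kuzmin}
Kuzmin, A.: CCR and CAR algebras are connected via a path of Cuntz-Toeplitz algebras. Comm. Math. Phys. \textbf{399}, 1623--1645 (2023)

\bibitem{MS}
Miyagawa, A., Speicher, R.: A dual and conjugate system for $q$-Gaussians for all $q$. Adv. Math. \textbf{413}, 108834 (2023)

\bibitem{OAI}
OpenAI: An isomorphism of the free group factors. Preprint, \url{github.com/openai/math} (2026)

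\bibitem{Popa}
Popa, S.: Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras. J. Operator Theory \textbf{9}, 253--268 (1983)

\bibitem{Powers}
Powers, R.T.: Simplicity of the $C^*$-algebra associated with the free group on two generators. Duke Math. J. \textbf{42}, 151--156 (1975)

\bibitem{Ricard}
Ricard, \'E.: Factoriality of $q$-Gaussian von Neumann algebras. Comm. Math. Phys. \textbf{257}, 659--665 (2005)

\bibitem{Rordam}
R{\o}rdam, M.: Classification of nuclear, simple $C^*$-algebras. Encyclopaedia Math. Sci., vol.~126, 1--145. Springer, Berlin (2002)

\bibitem{Shl98}
Shlyakhtenko, D.: Some applications of freeness with amalgamation. J. Reine Angew. Math. \textbf{500}, 191--212 (1998)

\bibitem{Shl26}
Shlyakhtenko, D.: On the isomorphism of semicircular algebras: free complementation in free group factors. arXiv:2610.19590 (2026)

\bibitem{V5}
Voiculescu, D.: The analogues of entropy and of Fisher's information measure in free probability theory, V. Noncommutative Hilbert transforms. Invent. Math. \textbf{132}, 189--227 (1998)

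\bibitem{V6}
Voiculescu, D.: The analogues of entropy and of Fisher's information measure in free probability theory, VI. Liberation and mutual free information. Adv. Math. \textbf{146}, 101--166 (1999)

\bibitem{Vcyc}
Voiculescu, D.: Cyclomorphy. Int. Math. Res. Not. \textbf{2002}(6), 299--332 (2002)

\end{thebibliography}

\end{document}
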